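# Small divisors and Ricci-flat metrics on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Ricci-flat Kähler metric on a K3 surface, we compute the Green energy of the square of a harmonic form exactly, as a sum over the roots of the K3 lattice. We deduce that the Dirichlet energy of the Ricci-flat potentials equals an explicit Brjuno sum, up to a bounded error. This determines which nef classes have potentials of finite energy. If the periods satisfy Brjuno's condition, then the Ricci-flat potentials are uniformly bounded and every nef class contains a closed positive current with continuous potentials. This proves a conjecture of Tosatti for almost every K3 surface. Brjuno's condition cannot be replaced by Cremer's.

## 1. Introduction

### 1.1. Small divisors on compact surfaces

Blow up $\mathbb P^2$ at nine points of a smooth cubic, and let $C$ be the strict transform of the cubic. Filip and Tosatti [FT26] showed that small divisors can prevent $C$ from having a holomorphic tubular neighborhood, and asked whether Brjuno's condition marks the threshold. The positivity of the nef class $[C]$ is insensitive to small divisors, since this class is always semipositive [CFSTZ].

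A K3 surface can be glued from two such rational surfaces, and the normal bundle of $C$ then becomes one of its periods [KU]. We study the effect of small periods on arbitrary nef classes of arbitrary K3 surfaces. Here they do affect positivity, and the effect is measured by a Brjuno sum.

### 1.2. Potentials of nef classes

Let $X$ be a K3 surface and $\Lambda=H^2(X,\mathbb Z)$. A *root* is a class $\delta\in\Lambda$ with $\delta^2=-2$. Fix a Ricci-flat Kähler form $\omega$ and a holomorphic 2-form $\Omega$, with $\int\omega^2=1$ and $\int\Omega\wedge\bar\Omega=2$. Put $h=[\omega]$ and $dd^c=2i\partial\bar\partial$.

We normalize nonzero nef classes by $\alpha\cdot h=1$, and write $\theta_\alpha$ for the $\omega$-harmonic representative. If $\alpha$ is Kähler, Yau's theorem gives a unique function $\varphi_\alpha$ of mean zero such that $\theta_\alpha+dd^c\varphi_\alpha$ is a Ricci-flat Kähler form.

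**Problem 1.1.** Does every nef class contain a closed positive current with bounded potentials? Are the functions $\varphi_\alpha$ uniformly bounded?

The existence of such currents was conjectured by Tosatti [To21]; see also [To25, §1.3]. It is known for nef and big classes [FT18] and for eigenclasses of automorphisms of positive entropy [Can]. It is also known on the boundary of the ample cone of projective K3 surfaces of Picard rank at least 3 without $(-2)$-curves [FT23]. The uniform bound along a ray towards a fibration class is proved in [DP, EGZ]. Uniqueness of the current is studied in [SSV, FO].

Let $\mathcal R(\alpha)$ be the set of roots with $\delta\cdot h<0<\delta\cdot\alpha$. Since $\alpha$ is nef, these roots have $\delta\cdot\Omega\ne0$. Their periods are our small divisors. Define
$$
\mathcal B(\alpha)=\sum_{\delta\in\mathcal R(\alpha)}(\delta\cdot\alpha)\log^+\frac1{|\delta\cdot\Omega|},\qquad
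\mathcal B_*(\alpha)=\sum_{\delta\in\mathcal R(\alpha)}|\delta\cdot h|\,(\delta\cdot\alpha)^2\log^+\frac1{|\delta\cdot\Omega|}.
$$
Every root that contributes has $|\delta\cdot h|(\delta\cdot\alpha)\le\frac32$, so $\mathcal B_*\le\frac32\mathcal B$. Our main theorem needs no hypothesis on $X$.

**Theorem 1.2.** *There is a constant $C=C(X,\omega)$ such that every normalized Kähler class $\alpha$ satisfies*
$$
\Big|\int_X|\nabla\varphi_\alpha|^2\,\omega^2-\frac1\pi\mathcal B_*(\alpha)\Big|\le C,
\qquad
\operatorname{osc}_X\varphi_\alpha\le\frac1{2\pi}\mathcal B(\alpha)+C .
$$
*Moreover, let $\alpha$ be a normalized nef class.*

*(a) It contains a closed positive current with potentials in $W^{1,2}$ if and only if $\mathcal B_*(\alpha)<\infty$.*

*(b) If $\mathcal B(\alpha)<\infty$, then $\varphi_{(1-\varepsilon)\alpha+\varepsilon h}$ converges uniformly as $\varepsilon\downarrow0$. In particular $\alpha$ contains a closed positive current with continuous potentials.*

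The first estimate parallels the theorem of Yoccoz and Buff–Chéritat [Yoc, BC], which gives the size of a quadratic Siegel disk in terms of the Brjuno function, up to a bounded error.

Bounded plurisubharmonic functions lie locally in $W^{1,2}$. So $\mathcal B_*<\infty$ is necessary for bounded potentials, and $\mathcal B<\infty$ is sufficient. We do not decide boundedness for classes with $\mathcal B_*<\infty=\mathcal B$.

### 1.3. Brjuno's condition

Fix a Euclidean norm on $\Lambda_{\mathbb R}$ and set
$$
\varpi(N)=\min\big(\{1\}\cup\{|\lambda\cdot\Omega| : \lambda\in\Lambda,\ \|\lambda\|\le N,\ \lambda\cdot\Omega\neq0\}\big).
$$

**Theorem 1.3.** *Suppose that*
$$
\sum_{k\ge0}2^{-k}\log\frac1{\varpi(2^k)}<\infty. \tag{1.1}
$$
*Then $\sup_\alpha\|\varphi_\alpha\|_{L^\infty}<\infty$, and every nef class on $X$ contains a closed positive current with continuous potentials. Condition (1.1) holds for almost every K3 surface, and for almost every polarized K3 surface of each degree.*

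The condition is sharp in the following sense.

**Theorem 1.4.** *Let $(c_k)$ be any sequence of positive numbers. There are a K3 surface, roots $\delta_k$ with $\|\delta_k\|\ge2^k$, a nef class $\alpha$ and $c>0$ such that*
$$
\tfrac12\le e^{c_k\|\delta_k\|}|\delta_k\cdot\Omega|\le1,\qquad
|\lambda\cdot\Omega|\ge ce^{-\sqrt{\|\lambda\|}}\ \text{ for }\lambda\in\Lambda\setminus\textstyle\bigcup_k\mathbb Z\delta_k,
$$
*and $\mathcal B_*(\alpha)\ge c\sum c_k$.*

On this surface Problem 1.1 has a positive answer exactly when $\sum c_k<\infty$, which is exactly when (1.1) holds. The choice $c_k=1/k$ shows that the Cremer-type condition $\log\varpi(N)=o(N)$ is not sufficient.

### 1.4. An exact formula

These results come from a statement about a single metric. Let $g$ be a hyperkähler metric on a K3 surface, with Kähler forms $\omega_1,\omega_2,\omega_3$. We always scale it so that $\mu=\omega_i^2$ is a probability measure. Let $P\subset\Lambda_{\mathbb R}$ be the span of the classes $[\omega_i]$, and put
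$$
a(\lambda)=\Big(\sum_i(\lambda\cdot[\omega_i])^2\Big)^{1/2}.
$$
Take $v\in P^\perp$ with $v^2=-1$, and let $\beta$ be its harmonic representative, which is anti-self-dual. With $\Delta=\operatorname{div}\nabla$, define $b$ and $\psi$ by
$$
\beta\wedge\beta=-b\,\mu,\qquad \Delta\psi=2(b-1),\qquad\int\psi\,\mu=0 .
$$

**Theorem 1.5.** *For every $g$ and $v$,*
$$
\int_X|\nabla\psi|^2\mu=\frac1{6\pi}\sum_{\delta^2=-2}\frac{\big(\delta\cdot v-a(\delta)\big)_+^4}{a(\delta)},
\qquad
\operatorname{osc}_X\psi\le\frac1{4\pi}\sum_{\delta^2=-2}\frac{\big(\delta\cdot v-a(\delta)\big)_+^2}{a(\delta)},
$$
*and both series converge.*

The left sides involve Yau's metric and its Green function, while the right sides involve only the periods. We write $E=\int|\nabla\psi|^2\mu$ and $M=\operatorname{osc}\psi$. The two series, without their constant factors, are denoted by $\Sigma_4$ and $\Sigma_2$.

### 1.5. Ideas from the proofs

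**Geodesics of metrics.** As in [FT21], we follow the Ricci-flat metrics along a hyperbolic geodesic in the Kähler cone. Their acceleration is $dd^c\psi$, so $\varphi_\alpha$ is a weighted integral of the functions $\psi$.

**A differential equation.** Such a geodesic lies in a hyperbolic three-space of metrics. On it $E$ is an eigenfunction of the Laplacian and $M$ is a subsolution, with poles at orbifold metrics. That an equation of this kind might exist is suggested by the four-derivative couplings of string theory on K3 [KOP, LSWY], and by the Laplace equation for the Kawazumi–Zhang invariant [DGPR]. We use no result from these works.

**Avoiding collapse.** A dense set of these three-spaces have compact arithmetic quotients. There the maximum principle proves Theorem 1.5, and the general case follows by continuity. No analysis of collapsing metrics is needed.

**Paper outline.** Section 2 derives the equation and computes the poles. Section 3 contains the lattice point estimates, and Section 4 proves Theorem 1.5. Section 5 proves Theorems 1.2–1.4. Section 6 contains complements and questions.

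## 2. A differential equation for Ricci-flat metrics

### 2.1. Useful facts from the literature

Call a positive three-plane $P\subset\Lambda_{\mathbb R}$ *regular* if $P^\perp$ contains no root.

**(F1)** [Huy, Chapters 7–8]. The Kähler cone is a connected component of the set of $(1,1)$-classes of positive square that are orthogonal to no $(1,1)$-root. The period map is surjective. By the Torelli theorem and Yau's theorem, the planes of marked hyperkähler K3 metrics are exactly the regular planes. The plane determines the marked metric up to isometry and the sign of the marking, and the metric depends smoothly on it. Thus $E$ is a smooth function and $M$ a continuous function of $(P,v)$, and both are $O(\Lambda)$-invariant.

**(F2)** [BM, LY]. On a compact Ricci-flat four-manifold, the mean-zero Green function of $-\Delta$ satisfies $G\ge-C\operatorname{diam}^2/\operatorname{Vol}$, with $C$ universal. It also satisfies $|G(z,z')|\le C'd(z,z')^{-2}$, where $C'$ depends on an upper diameter bound and a lower volume bound.

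**(F3)** [And, BKN, Kro]. Let $g_j$ be normalized hyperkähler K3 metrics of bounded diameter. If their curvature is bounded, a subsequence converges smoothly modulo diffeomorphisms. If $\varepsilon_j\to0$ and $g_j/\varepsilon_j$ has bounded curvature, then at any base points a subsequence converges smoothly to an ALE hyperkähler manifold $Y$. Either $Y$ is flat $\mathbb R^4$, or $H_2(Y,\mathbb Z)$ is an ADE root lattice. In rank one, $Y$ is the Eguchi–Hanson space, whose $L^2$ harmonic 2-forms make up a line [HHM].

We also need a version of the diameter bound of [To09].

**Lemma 2.1.** *Let $\omega,\omega'$ be Ricci-flat Kähler forms on the same K3 surface, with $\int\omega'^2=1$. Then*
$$
\operatorname{diam}(\omega)^2\le C\lambda_1(\omega')^{-1}\int\omega\wedge\omega',
$$
*where $C$ is universal.*

*Proof.* Both metrics have the same normalized volume measure. Let $f$ be the $\omega$-distance from one end of a diameter, of length $D$. By Bishop–Gromov, the balls of radius $D/4$ at the two ends have measure at least $4^{-4}$. So $f$ has variance at least $cD^2$. Now apply the Poincaré inequality for $\omega'$, using $|df|^2_{\omega'}\le\operatorname{tr}_{\omega'}\omega$. ∎

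### 2.2. Hyperbolic three-spaces of metrics

Let $W\subset\Lambda_{\mathbb R}$ be a subspace of signature $(3,1)$ such that $W^\perp$ contains no root. Let $\mathbb H_W$ be one sheet of $\{v\in W:v^2=-1\}$, with its hyperbolic Laplacian $\Delta_{\mathbb H}$. A point $v\in\mathbb H_W$ gives the pair $(v^\perp\cap W,v)$. Every pair $(P,v)$ in Theorem 1.5 arises in this way.

Write $\lambda=\lambda_W+w(\lambda)$ with $w(\lambda)\in W^\perp$, and put $|w|^2=-w^2$. Call a root *active* if $\delta\cdot v>a(\delta)$. This means that $\delta_W=-mp$ with $p\in\mathbb H_W$ and $m>0$, so it does not depend on the point $v\in\mathbb H_W$. We call $p$ the *pole* of $\delta$. We have $m^2=2-|w(\delta)|^2\le2$. If $r$ is the distance from $v$ to $p$, then
$$
\delta\cdot v=m\cosh r,\qquad a(\delta)=m\sinh r,\qquad
\frac{(\delta\cdot v-a(\delta))^n}{a(\delta)}=m^{n-1}\frac{e^{-nr}}{\sinh r}. \tag{2.1}
$$
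Away from $p$, the last function is an eigenfunction of $\Delta_{\mathbb H}$ with eigenvalue $n^2-1$.

The poles are exactly the points at which $v^\perp\cap W$ is not regular. They form a locally finite set. Indeed, in the Euclidean norm $\|\lambda\|^2=2a(\lambda)^2-\lambda^2$ attached to $P$, a root has $\|\delta\|^2=2+2a(\delta)^2$.

### 2.3. The equation

Fix $g$ and $v$, and let $I_i$ be the complex structure of $\omega_i$. For small $t$, let $\omega_i(t)$ be the Ricci-flat Kähler form on $(X,I_i)$ in the class $\cosh t\,[\omega_i]+\sinh t\,v$. Then $\omega_i(t)^2=\mu$, so $\omega_i(t)$ and the other two forms make a hyperkähler triple.

The form $\beta_i(t)=\dot\omega_i(t)$ is closed, primitive and of type $(1,1)$. It is therefore the harmonic representative of $\cosh t\,v+\sinh t\,[\omega_i]$. For $i=1,2,3$, these classes trace out three orthogonal geodesics of $\mathbb H_W$ through $v$.

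The form $\ddot\omega_i-\omega_i$ is exact, so
$$
\dot\beta_i=\omega_i+\sigma_i,\qquad\sigma_i=dd^c_{I_i}\psi_i(t),\qquad\int\psi_i(t)\,\mu=0. \tag{2.2}
$$
Differentiating $\omega_i\wedge\beta_i=0$ three times gives
$$
\begin{aligned}
\omega_i\wedge\sigma_i&=-\beta_i^2-\mu,\\
\omega_i\wedge\dot\sigma_i&=-3\beta_i\wedge\sigma_i,\\
\omega_i\wedge\ddot\sigma_i&=-4\beta_i\wedge\dot\sigma_i-3\omega_i\wedge\sigma_i-3\sigma_i^2 .
\end{aligned}\tag{2.3}
$$
Since $\omega_i\wedge dd^c_{I_i}f=\frac12(\Delta f)\mu$, the first line says that $\psi_i(t)$ is the function $\psi$ at time $t$. Let $E_i(t)$ be its energy.

**Proposition 2.2.** *At $t=0$,*
$$
\sum_i\ddot\psi_i=3\psi+3|\nabla\psi|^2-3E,\qquad\sum_i\ddot E_i=15E .
$$

*Proof.* Put $Z=\nabla\psi$ and $Q=\operatorname{div}(\Delta\psi\,\nabla\psi)$. At $t=0$ we have $\beta_i=\beta$ and $\sigma_i=\mathcal L_Z\omega_i$.

Consider the exact form $\sum_i\dot\sigma_i-3\mathcal L_Z\beta$. For $i\ne j$ we have $\omega_j\wedge\dot\sigma_i=0$, because $\dot\sigma_i$ has type $(1,1)$ for $I_i$. Applying $\mathcal L_Z$ to $\omega_j\wedge\beta=0$ gives $\omega_j\wedge\mathcal L_Z\beta=-\beta\wedge\sigma_j$. By the second line of (2.3), our form therefore has zero product with each $\omega_j$. It is exact and anti-self-dual, so it vanishes. Hence
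$$
\sum_i\beta\wedge\dot\sigma_i=\tfrac32\mathcal L_Z(\beta^2)=-\tfrac32\operatorname{div}(bZ)\,\mu=-\big(\tfrac32\Delta\psi+\tfrac34Q\big)\mu. \tag{2.4}
$$

Next, decompose the Hessian orthogonally as
$$
\nabla^2\psi=\tfrac14\Delta\psi\cdot\mathrm{Id}+H_1+H_2+H_3,
$$
where $H_i$ commutes with $I_i$ and anticommutes with the other two complex structures. Then $\sigma_i=\frac12\Delta\psi\,\omega_i+2g(I_iH_i\cdot,\cdot)$. The second term is anti-self-dual, with square $-|H_i|^2\mu$. By Bochner's formula and Ricci-flatness,
$$
\sum_i\sigma_i^2=\big((\Delta\psi)^2-|\nabla^2\psi|^2\big)\mu=\big(Q-\tfrac12\Delta|\nabla\psi|^2\big)\mu. \tag{2.5}
$$

Sum the last line of (2.3) over $i$, using $\sum\omega_i\wedge\sigma_i=\frac32\Delta\psi\,\mu$. The terms in $Q$ cancel, and
$$
\tfrac12\Delta\sum_i\ddot\psi_i=\tfrac32\Delta\psi+\tfrac32\Delta|\nabla\psi|^2 .
$$
Each $\ddot\psi_i$ has mean zero, so the first identity follows.

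For the second, start from $E_i=-2\int\psi_i\,\omega_i\wedge\sigma_i$. Integration by parts and (2.3) give $\dot E_i=10\int\psi_i\,\beta_i\wedge\sigma_i$. Differentiating again,
$$
\ddot E_i=20\int\psi\,\beta\wedge\dot\sigma_i+10\int\psi\,(\omega_i+\sigma_i)\wedge\sigma_i .
$$
By (2.4) and (2.5),
$$
\sum_i\ddot E_i=15E-5\int\psi\,(Q+\Delta|\nabla\psi|^2)\,\mu.
$$
The last integral vanishes after integration by parts. ∎

**Corollary 2.3.** *Away from the poles, $\Delta_{\mathbb H}E=15E$. If $\phi$ is smooth and $M-\phi$ has a local maximum at a point $v$ which is not a pole, then $\Delta_{\mathbb H}\phi(v)\ge3M(v)$.*

*Proof.* The first statement is immediate. For the second, let $z_+$ and $z_-$ be a maximum point and a minimum point of $\psi$. Along the $i$-th geodesic, $\psi_i(t)(z_+)-\psi_i(t)(z_-)-\phi$ has a local maximum at $t=0$. Add the three second derivatives, and use $\nabla\psi(z_\pm)=0$. ∎

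### 2.4. The poles

The geometry near a simple pole is classical; compare [KT].

**Proposition 2.4.** *Suppose that $p$ is the pole of exactly one active root $\delta$. As $v\to p$,*
$$
a(\delta)M\to\frac{m^2}{4\pi},\qquad a(\delta)E\to\frac{m^4}{6\pi}.
$$

*Proof.* Take $v_j\to p$, with metrics $g_j$, and let $a_j$ be the corresponding values of $a(\delta)$. We may pass to subsequences freely.

**The bubble.** Let $v_j'$ lie on the ray from $p$ through $v_j$, at a fixed small distance from $p$. The metrics at $v_j'$ belong to a compact family. By (F1), the metrics at $v_j$ and $v_j'$ are Kähler for a common complex structure. So Lemma 2.1 bounds $\operatorname{diam}g_j$.

Put $\varepsilon_j^{-1}=\max|\mathrm{Rm}(g_j)|$, attained at $z_j$. Then $\varepsilon_j\to0$. Otherwise $\delta$, whose harmonic representative has bounded $L^2$ norm, would give a root with $a=0$ on a smooth limit. By (F3), $(g_j/\varepsilon_j,z_j)$ converges to a nonflat ALE space $Y$.

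Each root of $H_2(Y,\mathbb Z)$ gives a sequence of roots of $\Lambda$ with $a\to0$. These lie in a finite set, so they equal $\pm\delta$ for large $j$. Intersection numbers are preserved, so $H_2(Y)$ has rank one. Thus $Y$ is the Eguchi–Hanson space, and $a_j/\varepsilon_j$ tends to the area of its $(-2)$-sphere.

Consequently $\hat g_j=g_j/a_j$ has bounded geometry, and its limit at $z_j$ is the Eguchi–Hanson space with sphere of area one. We now call this space $Y$. At base points whose $\hat g_j$-distance from $z_j$ tends to infinity, the limit is $\mathbb R^4$. Any other limit would give two disjoint cycles in the class $\delta$.

**The harmonic form.** The $L^2$ norm of a 2-form is scale invariant. So $\beta_j$ converges locally smoothly to an $L^2$ harmonic form on each limit. On $\mathbb R^4$ this form is zero.

On $Y$, use the standard radial coordinate $\varrho\ge\varrho_0$, where $\pi\varrho_0^2=1$. For radial functions,
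$$
\mu_Y=2\pi^2\varrho^3d\varrho,\qquad\Delta f=\varrho^{-3}\big((\varrho^3-\varrho_0^4/\varrho)f'\big)' .
$$
The limit form has norm proportional to $\varrho^{-4}$. Its period on the sphere is $\pm m$, so its square has integral $-m^2/2$. Its density is therefore $b_Y=m^2\varrho_0^4\pi^{-2}\varrho^{-8}$.

**The potential.** Put $\Psi_j=a_j\psi_j$ and $\hat b_j=a_j^2b_j$. Then $\Delta_{\hat g_j}\Psi_j=2\hat b_j-2a_j^2$, and $\hat b_j$ is uniformly bounded. We have $\psi_j(z)=-\int G(z,\cdot)\,b_j\mu$, and $b_j\mu$ has mass one. So (F2) gives, for every $R$,
$$
|\Psi_j(z)|\le CR^{-2}+CR^2\sup_{B_{\hat g_j}(z,R)}\hat b_j .
$$
Hence $\Psi_j$ is uniformly bounded, and tends to zero along any sequence of points whose $\hat g_j$-distance from $z_j$ diverges. On $Y$ it converges to the unique solution of $\Delta\Psi=2b_Y$ that vanishes at infinity, namely $\Psi=-m^2/(4\pi^2\varrho^2)$. It follows that
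$$
a_jM\to\sup|\Psi|=\frac{m^2}{4\pi},\qquad
a_jE=-2\int\Psi_j\,b_j\mu\to-2\int_Y\Psi\, b_Y\mu_Y=\frac{m^4}{6\pi}.\qquad∎
$$

## 3. Counting roots

### 3.1. Convergence of the series

Let $P$ range over a compact set of positive three-planes, regular or not. Let $v\in P^\perp$ satisfy $v^2=-1$, and put $W=P\oplus\mathbb Rv$. Let $\xi(\lambda)\in\mathbb R^3$ list the products of $\lambda$ with an orthonormal basis of $P$, so that $|\xi|=a$. The constants below depend only on the compact set.

**Lemma 3.1.** *Let $\gamma=1/23$ and $1\le S\le N$. At most $CNS^{2-\gamma}$ active roots satisfy*
$$
|\xi|\ge S,\qquad|\xi_1|\le N,\qquad\xi_2^2+\xi_3^2\le4S^2.
$$

*Proof.* Put $R=\sqrt S$, and cover the given region of $\mathbb R^3$ by $CNS^2/R^3$ cubes of side $R$. It suffices to show that each cube accounts for at most $CR^{3-2\gamma}$ of these roots.

Fix one such root $\delta_0$, and let $\delta=\delta_0+\lambda$ be another in the same cube. Active roots satisfy $|w|<\sqrt2$, $-2\le\delta_W^2<0$ and $0<\delta\cdot v-|\xi|\le\sqrt2$. Hence $\lambda$ lies in the symmetric convex body
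$$
B=\{\|\lambda\|\le CR,\ |w(\lambda)|\le3,\ |\lambda\cdot(\delta_0)_W|\le CR^2\}.
$$
Since $\|(\delta_0)_W\|\ge R^2$, this body is within bounded distance of a three-dimensional ball of radius $CR$. So $2B$ contains at most $CR^3$ lattice points. Let $K=\lceil R^{2\gamma}\rceil$.

Suppose that $K^{-1}B$ contains a lattice vector $\lambda_0$ with $\lambda_0^2\ne0$. A line in this direction contains at most two roots. So the map $(\delta,i)\mapsto\delta-\delta_0+i\lambda_0\in2B$, for $1\le i\le K$, is at most two-to-one. This gives at most $CR^3/K$ roots.

Otherwise all lattice vectors in $K^{-1}B$ are isotropic. Cover $B$ by $CK^{22}R$ sets whose difference sets lie in $K^{-1}B\cap\{|\lambda\cdot v|\le1\}$. An isotropic vector there has $|\xi|^2=(\lambda\cdot v)^2+|w|^2\le10$, so it has bounded norm. Each set thus contains boundedly many lattice points, which gives at most $CK^{22}R$ roots. Both bounds are $O(R^{3-2\gamma})$. ∎

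An active root has $\delta\cdot v-a(\delta)\le1/a(\delta)$. The roots with $S\le a(\delta)<2S$ therefore contribute $O(S^{-\gamma})$ to $\Sigma_2$ and $\Sigma_4$. This proves:

**Corollary 3.2.** *The tails of $\Sigma_2$ and $\Sigma_4$ converge locally uniformly in $(P,v)$. In particular both sums are continuous where $P$ is regular.*

### 3.2. Roots near a ray

Now fix $(X,\omega,\Omega)$ and its plane $P$. Let $v$ be a real $(1,1)$-class with $v\cdot h=0$ and $v^2=-1$. For $\lambda\in\Lambda_{\mathbb R}$ put
$$
x=\lambda\cdot(v+h),\qquad y=\lambda\cdot(v-h),\qquad s=|\lambda\cdot\Omega|.
$$
Then $\lambda^2=-xy+s^2-|w|^2$. Constants will not depend on $v$.

Given $S\ge1$ and $0<\varepsilon\le2S$, define for $j\ge0$
$$
B_j=\{|x|\le3Se^{-j},\ |y|\le6Se^j,\ s\le\varepsilon,\ |w|\le2\},\qquad n_j=\#(\Lambda\cap B_j).
$$
A vector has *level* $j$ if $3Se^{-j-1}<|x|\le3Se^{-j}$. Call $j$ *occupied* if $B_j$ contains a lattice vector of level $j$.

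A root with $0<x\le y$, $s\le\varepsilon$ and $|w|\le2$ has $xy\le6S^2$. It therefore has some level $j\ge0$, and it lies in $B_j$.

**Lemma 3.3.** *There are universal constants $C$ and $q<1$ with the following property. If $i\le j$, and $k$ of the indices in $[i,j)$ are occupied, then $e^{-j}n_j\le Cq^ke^{-i}n_i$.*

*Proof.* We use Gaussian sums, as in [Ban]. Rescale the coordinates so that $B_j=\{|x|\le e^{-j},\,|y|\le e^j,\,s\le1,\,|w|\le1\}$. Put
$$
\rho_t(\lambda)=\exp\big(-\pi(e^{2t}x^2+e^{-2t}y^2+s^2+|w|^2)\big),\qquad\Theta(t)=\sum_{\lambda\in\Lambda}\rho_t(\lambda).
$$
Each translate of $\frac12B_j$ contains at most $n_j$ lattice points, so $\Theta(j)$ is comparable to $n_j$.

The function $(1-2\pi e^{-2t}y^2)\rho_t$ has nonnegative Fourier transform. By Poisson summation its sum over $\Lambda$ is nonnegative. Therefore
$$
\frac d{dt}\log(e^{-t}\Theta)\le-\frac{2\pi}\Theta\sum_\lambda e^{2t}x^2\rho_t\le0 .
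$$

Suppose that $j$ is occupied by $\lambda_0$, and let $t\in[j,j+1]$. Then $\rho_t(\lambda_0)\ge c$ and $e^t|x(\lambda_0)|>1/e$. Translation by $\pm\lambda_0$ maps $\{e^t|x|<1/(2e)\}$ into its complement. Also
$$
\rho_t(\lambda+\lambda_0)+\rho_t(\lambda-\lambda_0)\ge2\rho_t(\lambda_0)\rho_t(\lambda).
$$
So the complement carries a definite proportion of $\Theta(t)$. Thus $e^{-t}\Theta$ drops by a definite factor on $[j,j+1]$. ∎

**Proposition 3.4.** *Consider roots with $0<x\le y$.*

*(a) The sum of $x$ over those with $s\le1$ is at most $C$.*

*(b) The sum of $x/s^4$ over the active ones with $s\ge1$ is at most $C$.*

*(c) If $\varepsilon<\varpi(N)$, the sum of $x$ over those with $0<s\le\varepsilon$ is at most $C/N$.*

*Proof.* All the roots in question have $|w|\le2$.

(a) Take $S=\varepsilon=1$. The sum is at most $3\sum e^{-j}n_j$, taken over occupied $j$. By Lemma 3.3 this is at most $Cn_0\le C$.

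(b) Take $S\ge1$ and $\varepsilon=2S$. Let $\nu_j$ count the roots in (b) of level $j$ with $S\le s<2S$. Let $k$ be the number of occupied indices below $j$. Since $n_0\le CS^4$, Lemmas 3.3 and 3.1 give respectively
$$
\nu_j\le Ce^jq^kS^4,\qquad\nu_j\le Ce^jS^{3-\gamma}.
$$
A weighted geometric mean gives $\nu_j\le Ce^jq^{k\gamma/4}S^{3-\gamma/2}$. Summing over occupied $j$, these roots contribute at most $CS^{-\gamma/2}$. Now sum over $S=1,2,4,\dots$.

(c) Take $S=1$. Let $i$ be the first index for which $B_i$ contains a lattice vector $\lambda$ with $s(\lambda)\ne0$; if there is none, the sum is empty. By Lemma 3.3 the sum is at most $Ce^{-i}n_i$. We must show that $N\le Ce^i/n_i$.

By the definition of $\varpi$ we have $N\le C\|\lambda\|\le Ce^i$. This suffices when $n_i$ is bounded, so assume that $n_i$ is large. Then $i\ge1$.

The lattice vectors in $\frac1{10}B_i\subset B_{i-1}$ have type $(1,1)$. Their pairwise products are integers of modulus less than one, and hence vanish. Since $H^{1,1}$ has signature $(1,19)$, these vectors are the multiples $kf$, $|k|\le n$, of a single vector $f$. A covering argument gives $n_i\le C(n+1)$, so $n$ is large.

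We have $|x(f)|,|w(f)|\le C/n$ and $s(f)=0$. As $f$ is a nonzero lattice vector, it follows that $c\le|y(f)|\le Ce^i/n$. Choose an integer $k$ with $|k|\le Ce^i$ and $|y(\lambda-kf)|\le|y(f)|$. Then $\|\lambda-kf\|\le Ce^i/n$, and $\lambda-kf$ has the same nonzero period as $\lambda$. Hence $N\le Ce^i/n$. ∎

## 4. The exact formula

We prove Theorem 1.5. Let $u$ be either of the functions
$$
\Big|E-\frac{\Sigma_4}{6\pi}\Big|,\qquad\Big(M-\frac{\Sigma_2}{4\pi}\Big)_+ .
$$
It is continuous and $O(\Lambda)$-invariant on the pairs $(P,v)$ with $P$ regular. We must show that $u=0$.

### 4.1. The maximum principle

**Lemma 4.1.** *Let $D\subset\mathbb H_W$ be a ball with center $v_0$ and radius $R$, with no pole on its boundary. If $v\in D$ is not a pole, then*
$$
u(v)\le\frac{\cosh d(v,v_0)}{\cosh R}\max_{\partial D}u .
$$

*Proof.* First suppose that $W$ is *generic*, meaning that any two nonproportional roots have linearly independent projections to $W$. Then each pole belongs to just one active root. By Proposition 2.4, Corollary 3.2 and (2.1), $u=o(1/r_p)$ at each pole $p$, where $r_p=d(\cdot,p)$.

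Away from the poles, $\Delta_{\mathbb H}\Sigma_4=15\Sigma_4$ and $\Delta_{\mathbb H}\Sigma_2=3\Sigma_2$. By Corollary 2.3, if $\phi$ is smooth and $u-\phi$ has a local maximum at a point where $u>0$, then $\Delta_{\mathbb H}\phi\ge3u$ there. For $\varepsilon>0$ take
$$
\phi=\frac{\cosh d(\cdot,v_0)}{\cosh R}\max_{\partial D}u+\varepsilon\sum_{p\in D}\frac{e^{-2r_p}}{\sinh r_p}.
$$
This function satisfies $\Delta_{\mathbb H}\phi=3\phi$. The difference $u-\phi$ is nonpositive on $\partial D$ and tends to $-\infty$ at the poles. At a positive maximum we would get $3\phi\ge3u>3\phi$. So $u\le\phi$, and we let $\varepsilon\to0$.

Genericity excludes countably many proper algebraic sets. For any $W$ there are thus $\gamma_n\to1$ in $SO(\Lambda_{\mathbb R})$ with $\gamma_nW$ generic. Regularity is an open condition, so for large $n$ the inequality applies to $\gamma_nD$ and $\gamma_nv$. It passes to the limit by continuity of $u$. ∎

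### 4.2. Compact quotients

Suppose that $W$ is rational and contains no nonzero rational isotropic vector. Then $O(W\cap\Lambda)$ is cocompact in $O(W)$ [BHC]. A subgroup of finite index preserves $\mathbb H_W$ and extends, by the identity on $W^\perp$, to isometries of $\Lambda$.

Apply Lemma 4.1 to a ball containing a fundamental domain. This shows that $u$ is bounded on $\mathbb H_W$. Apply it again with $v=v_0$ and $R\to\infty$. This shows that $u=0$ on $\mathbb H_W$.

Such subspaces exist. The lattice $\Lambda=U^3\oplus E_8(-1)^2$ contains orthogonal vectors of squares $2,2,2,-14$, and $7$ is not a sum of three rational squares. By the Cayley transform, rational isometries are dense near the identity of $SO(\Lambda_{\mathbb R})$, hence in its identity component. That component acts transitively on the subspaces of signature $(3,1)$. So the subspaces just considered are dense, and $u=0$ by continuity. ∎

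## 5. Proof of the main theorem

### 5.1. Integration along a geodesic

Write a normalized nef class $\alpha\ne h$ as $h+(\tanh T)v$, with $v$ as in §3.2 and $0<T\le\infty$. For $0\le t<T$ the class $h_t=\cosh t\,h+\sinh t\,v$ is Kähler. Let $\omega_t$ be its Ricci-flat form. Let $\beta_t,\psi_t,E(t),M(t),\Sigma_n(t)$ be the objects attached to the point $v_t=\sinh t\,h+\cosh t\,v$. Put
$$
\chi(t)=\frac{\sinh(T-t)}{\cosh T}\quad(0\le t\le T),\qquad\chi(t)=0\quad(t\ge T),
$$
with $\chi(t)=e^{-t}$ if $T=\infty$. The function $\chi$ increases with $T$.

**Lemma 5.1.** *If $\alpha$ is Kähler, then*
$$
\varphi_\alpha=\int_0^T\chi(t)\psi_t\,dt,\qquad\int_X|\nabla\varphi_\alpha|^2\omega^2=3\int_0^T\sinh t\;\chi(t)^2E(t)\,dt .
$$

*Proof.* Define
$$
A_t=\cosh(T-t)\,\omega_t+\sinh(T-t)\,\beta_t,\qquad A'_t=\cosh t\,\omega_t-\sinh t\,\beta_t,
$$
$$
f_t=\int_t^T\sinh(T-r)\psi_r\,dr,\qquad f'_t=\int_0^t\sinh r\,\psi_r\,dr .
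$$
By (2.2), $\omega_T=A_t+dd^cf_t$ and $\omega=A_t'+dd^cf_t'$. Since $A_0=\cosh T\,\theta_\alpha$, we get $f_0=\cosh T\,\varphi_\alpha$. This is the first formula.

Now let
$$
F(t)=\int f_t(\omega_T+A_t)\wedge\omega+\int f_t'A_t^2.
$$
Then $F(T)=0$ and $F(0)=-\frac12\int|\nabla f_0|^2\omega^2$. Integration by parts gives
$$
\dot F=2\int\dot f_t\,A_t\wedge A_t'+\int\dot f_t'\,A_t^2 .
$$
We have $\omega_t\wedge\beta_t=0$, $\int\psi_t\omega_t^2=0$ and $\int\psi_t\beta_t^2=E(t)/2$. Hence $\dot F=\frac32\sinh t\,\sinh^2(T-t)\,E(t)$, which gives the second formula. ∎

**Proposition 5.2.** *Uniformly in the nef class $\alpha$,*
$$
\int_0^T\chi\,\Sigma_2\,dt\le2\mathcal B(\alpha)+C,\qquad\int_0^T\sinh t\;\chi^2\,\Sigma_4\,dt=2\mathcal B_*(\alpha)+O(1).
$$

*Proof.* Put $\phi_2(t)=\chi(|t|)$. Put $\phi_4(t)=\sinh t\,\chi(t)^2$ for $t\ge0$, and $\phi_4(t)=0$ for $t<0$. Both functions are Lipschitz, and $|\phi_n|+|\dot\phi_n|\le Ce^{-t}$.

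For an active root, let $\kappa=\sqrt{xy}=\sqrt{m^2+s^2}$. Define $t_\delta$ by $x=\kappa e^{-t_\delta}$, and put $\tau=t-t_\delta$. At time $t$,
$$
\delta\cdot h_t=\kappa\sinh\tau,\qquad\delta\cdot v_t=\kappa\cosh\tau,\qquad a=\sqrt{\kappa^2\sinh^2\tau+s^2}.
$$
The contribution of $\delta$ to $\Sigma_n$ is $K_n=\ell^n/a$, where
$$
\ell=\kappa\cosh\tau-a=\frac{m^2}{\kappa\cosh\tau+a}\le\sqrt2 .
$$
In particular $K_4\le2K_2$. We split the active roots into three groups.

**Roots with $t_\delta\le0$.** For $t\ge0$ we have $K_2(t)\le K_2(0)$. These roots contribute $O(\Sigma_2(0))$, which is bounded by Corollary 3.2.

**Roots with $t_\delta>0$ and $s\ge1$.** Here $K_2\le4s^{-3}\cosh^{-2}\tau$. So $\int e^{-t}K_2\,dt\le Cx/s^4$. The total is bounded by Proposition 3.4(b).

**Roots with $t_\delta>0$ and $s<1$.** Here $\kappa\le\sqrt3$. For $|\tau|\ge1$ we have $K_n\le C\kappa e^{-3|\tau|}$. For $|\tau|\le1$ we have
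$$
K_n=\kappa^{n-1}\Big((\tau^2+s^2/\kappa^2)^{-1/2}+O(1)\Big),\qquad\phi_n(t)=\phi_n(t_\delta)+O(e^{-t_\delta}|\tau|).
$$
Therefore
$$
\int_{\mathbb R}\phi_nK_n\,dt=2\kappa^{n-1}\phi_n(t_\delta)\log\frac\kappa s+O(x). \tag{5.1}
$$
If $s=0$, then $t_\delta\ge T$, because $h_t$ is Kähler for $0\le t<T$. In that case $\phi_n(t_\delta)=0$, and (5.1) holds without its main term. The errors have bounded sum by Proposition 3.4(a).

For the main terms, note that $\delta\cdot h=-\kappa\sinh t_\delta<0$ and
$$
\kappa\phi_2(t_\delta)=(\delta\cdot\alpha)_+\le x,\qquad\kappa^3\phi_4(t_\delta)=|\delta\cdot h|(\delta\cdot\alpha)_+^2\le\kappa^2x .
$$
The first estimate of the proposition follows, since $\log(\kappa/s)\le\log(1/s)+1$.

In the second, replacing $\log(\kappa/s)$ by $\log(1/s)$ costs $O(x)$ for each root. It remains to add the inactive roots of $\mathcal R(\alpha)$ with $s<1$. They satisfy $0<x<y$ and $xy\le s^2$. Each contributes at most $xs^2\log(1/s)\le x$ to $\mathcal B_*$. Proposition 3.4(a) bounds both corrections. ∎

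### 5.2. Proof of Theorem 1.2

The two estimates for Kähler classes follow from Theorem 1.5, Lemma 5.1 and Proposition 5.2.

Let $\alpha$ be nef. Put $\alpha_\varepsilon=(1-\varepsilon)\alpha+\varepsilon h$ and $\varphi_\varepsilon=\varphi_{\alpha_\varepsilon}$. These classes lie on the same geodesic, and their weights increase to $\chi$ as $\varepsilon\downarrow0$. If $\mathcal B(\alpha)<\infty$, then
$$
\int_0^T\chi\|\psi_t\|_{L^\infty}\,dt\le\int_0^T\chi M\,dt<\infty.
$$
Dominated convergence proves (b).

For (a), note that $\mathcal B_*(\alpha_\varepsilon)$ increases to $\mathcal B_*(\alpha)$. So $\mathcal B_*(\alpha)<\infty$ if and only if $\varphi_\varepsilon$ is bounded in $W^{1,2}$. In that case a weak limit is the potential of a closed positive current in $\alpha$.

Conversely, suppose that $\theta_\alpha+dd^cu\ge0$, where $u\in W^{1,2}$ has mean zero. The function $(1-\varepsilon)u-\varphi_\varepsilon$ has mean zero. Its Laplacian for the Ricci-flat metric in $\alpha_\varepsilon$ is at least $-4$. By Lemma 2.1 and (F2), it is uniformly bounded above. Since $u$ is bounded above, $\varphi_\varepsilon-u+C\ge0$ for a uniform $C$.

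For the fixed metric $\omega$ we also have $\Delta\varphi_\varepsilon+4\ge0$. Multiplying these two inequalities and integrating gives
$$
\|\nabla\varphi_\varepsilon\|_{L^2}^2\le\|\nabla u\|_{L^2}\|\nabla\varphi_\varepsilon\|_{L^2}+4C .
$$
So $\varphi_\varepsilon$ is bounded in $W^{1,2}$. ∎

### 5.3. Proof of Theorem 1.3

A root in $\mathcal R(\alpha)$ has $s>0$ and $0<\delta\cdot\alpha\le x<y$. By parts (a) and (c) of Proposition 3.4,
$$
\mathcal B(\alpha)\le\int_0^1\Big(\sum_{\delta\in\mathcal R(\alpha),\ s\le\varepsilon}x\Big)\frac{d\varepsilon}\varepsilon\le C\sum_{k\ge0}2^{-k}\log\frac1{\varpi(2^k)} .
$$
This bound is uniform in $\alpha$, so the first assertion follows from Theorem 1.2.

For the second, let $\Omega_0$ lie in a compact subset of the period domain. Let $\nu\in\Lambda$ be zero or primitive, with $\nu\cdot\Omega_0=0$. The nearby periods orthogonal to $\nu$ are parametrized, up to normalization, by
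$$
\zeta\mapsto\Omega_0+\zeta-\tfrac14\zeta^2\bar\Omega_0,\qquad\zeta\perp\Omega_0,\bar\Omega_0,\nu .
$$
For $\lambda\in\Lambda\setminus\mathbb Z\nu$, the period of $\lambda$ is a quadratic polynomial in $\zeta$. Its constant or linear part has size at least $c\operatorname{dist}(\lambda,\mathbb R\nu)\ge c'/(1+\|\nu\|)$. By the Remez inequality [BG], the proportion of a small ball $\|\zeta\|<r$ on which $|\lambda\cdot\Omega|<\varepsilon$ is at most
$$
C\big(\varepsilon(1+\|\nu\|)/r\big)^{1/2}. \tag{5.2}
$$
By Borel–Cantelli, almost every $\Omega\perp\nu$ satisfies $|\lambda\cdot\Omega|\ge c(\Omega)\|\lambda\|^{-50}$ for all $\lambda\notin\mathbb Z\nu$. This implies (1.1). Take $\nu=0$, or take $\nu$ to be the polarization. ∎

### 5.4. Proof of Theorem 1.4

We work in a small ball of the period domain, with a continuous choice of real $(1,1)$-class $h=h(\Omega)$ of square one. Call $\Omega$ *Diophantine* if $|\lambda\cdot\Omega|\ge c(\Omega)\|\lambda\|^{-50}$ for all nonzero $\lambda\in\Lambda$.

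We construct Diophantine periods $\Omega_k$, isotropic $(1,1)$-classes $\alpha_k$ with $\alpha_k\cdot h=1$, and roots $\delta_k$, such that
$$
|\lambda\cdot\Omega_k|>c'e^{-\sqrt{\|\lambda\|}}\qquad\text{for all nonzero }\lambda\notin\textstyle\bigcup_{1\le i\le k}\mathbb Z\delta_i . \tag{5.3}
$$
Start with any such $\Omega_0$ and $\alpha_0$, and a small $c'\in(0,1)$. In the step from $k$ to $k+1$, the integer $n$ is large, and implied constants may depend on $k$.

**The root.** Fix an isotropic $f_0\in\Lambda$ and a root $\rho$, neither orthogonal to $\alpha_k$. Let $z\in\Lambda$ be nearest to $n\alpha_k$. Then $f=2(z\cdot f_0)z-z^2f_0$ is isotropic, and $f=2n^2(\alpha_k\cdot f_0)\alpha_k+O(n)$.

By Cramer's rule, $\{\rho,f\}^\perp$ is spanned by lattice vectors of norm $O(n^2)$. It therefore contains a lattice vector $u$ with $u^2\ne0$ and $\|u\|=O(n^2)$. The vector
$$
\delta=\pm\Big(\rho+(\rho\cdot f)\big(nu-\tfrac12n^2u^2f\big)\Big)
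$$
is a root, and $n\le\|\delta\|\le Cn^{10}$. For one choice of sign, its direction is within $O(1/n)$ of that of $-\alpha_k$. Put $\delta_{k+1}=\delta$.

**The period.** The plane $\langle\delta,h\rangle$ is within $O(1/n)$ of the nondegenerate plane $\langle\alpha_k,h\rangle$. So there are periods orthogonal to $\delta$ within $O(1/n)$ of $\Omega_k$. Since $\Omega_k$ is Diophantine, a change of this size preserves (5.3) for $\|\lambda\|\le n^{1/100}$. By (5.2), we can choose such a period $\Omega'\perp\delta$ with
$$
|\lambda\cdot\Omega'|\ge2e^{-\|\lambda\|^{1/4}}\qquad\text{for }\lambda\notin\mathbb Z\delta,\ \|\lambda\|>n^{1/100}.
$$

Put $s=e^{-c_{k+1}\|\delta\|}$. At distance $O(s/\|\delta\|)$ from $\Omega'$ there is a ball, of radius comparable to $s/\|\delta\|$, on which $s/2<|\delta\cdot\Omega|<s$. On this ball, (5.3) for $k+1$ holds whenever $\|\lambda\|\le\log^3(1/s)$. By (5.2) with $\nu=0$, the remaining $\lambda$ exclude a proportion $o(1)$ of the ball. Choose a Diophantine $\Omega_{k+1}$ in what is left.

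**The class.** At $\Omega_{k+1}$, write the $(1,1)$-part of $\delta$ as $-Yh-Y'v$, where $v\perp h$, $v^2=-1$ and $Y,Y'>0$. Then $Y'^2=Y^2+2+o(1)$. Put $\alpha_{k+1}=h+v$. This class tends to $\alpha_k$ as $n\to\infty$, and
$$
\delta\cdot\alpha_{k+1}=Y'-Y=\frac{1+o(1)}Y.
$$
So the term of $\delta$ in $\mathcal B_*(\alpha_{k+1})$ is $(1+o(1))c_{k+1}\|\delta\|/Y$. It exceeds $c\,c_{k+1}$, with $c$ independent of $k$, because $Y=|\delta\cdot h|$ and $h$ is bounded.

**The limit.** The inequalities obtained for each $\delta_k$ are open conditions. Taking each $n$ large enough, we ensure that $(\Omega_k,\alpha_k)$ converges to a pair $(\Omega,\alpha)$ satisfying all of them. The weak form of (5.3) also passes to the limit. The K3 surface with period $\Omega$ has Picard number zero. By (F1), after choosing the sign of the marking, $h$ is Kähler and $\alpha$ is nef. ∎

## 6. Complements and Questions

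### 6.1. A polynomial identity

The function $\psi$ depends quadratically on $v$, so $E$ extends to a quartic form on $P^\perp$. Theorem 1.5 therefore shows that
$$
v\longmapsto\sum_{\delta^2=-2}\frac{\big(\delta\cdot v-a(\delta)|v|\big)_+^4}{a(\delta)}
$$
is a polynomial, although none of its terms is. This resembles Zagier's constant sums of positive parts of quadratic polynomials [Zag].

### 6.2. A check in a collapsing limit

The following computation is heuristic and is not used above. Suppose that $g$ is close to a long flat neck $T^3\times[0,L]$, and that $\beta$ is concentrated at one end. Then $\psi''\approx-2$ on the neck, which gives $E\approx\frac43L^2$.

The relevant roots are $\rho+\lambda$, where $\rho$ is a root of the $E_8$ lattice at that end and $\lambda\in H_2(T^3,\mathbb Z)$. The vectors $\xi(\lambda)$ form a lattice of covolume $1/(4L^2)$. Replacing the sum over $\lambda$ by an integral, the series in Theorem 1.5 becomes
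$$
\frac{4L^2}{45}\sum_\rho(\rho\cdot v)_+^6.
$$
The roots of $E_8$ form a spherical 7-design, so the last sum equals $15$. We recover $\frac43L^2$.

### 6.3. Questions

**Question 6.1.** Is $\mathcal B(\alpha)<\infty$ necessary for bounded potentials?

By Theorem 1.2 the answer is yes whenever $|\delta\cdot h|(\delta\cdot\alpha)$ is bounded below on the roots that contribute to $\mathcal B(\alpha)$. The open case concerns rays that cross the walls $\delta^\perp$ almost tangentially.

**Question 6.2.** Does Theorem 1.5 extend to compact hyperkähler manifolds of higher dimension, with roots replaced by the classes that define the walls of Kähler cones?

## References

- [And] M. Anderson, *Ricci curvature bounds and Einstein metrics on compact manifolds*, J. Amer. Math. Soc. 2 (1989).
- [Ban] W. Banaszczyk, *New bounds in some transference theorems in the geometry of numbers*, Math. Ann. 296 (1993).
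- [BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).
- [BM] S. Bando, T. Mabuchi, *Uniqueness of Einstein Kähler metrics modulo connected group actions*, Adv. Stud. Pure Math. 10 (1987).
- [BHC] A. Borel, Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. 75 (1962).
- [BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in n variables*, Math. USSR Izv. 7 (1973).
- [BC] X. Buff, A. Chéritat, *Upper bound for the size of quadratic Siegel disks*, Invent. Math. 156 (2004).
- [Can] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).
- [CFSTZ] Y. Chen, S. Filip, S. Sun, V. Tosatti, J. Zhang, *Compact Kähler surfaces with semipositive anticanonical bundle*, arXiv:2609.26716.
- [DP] J.-P. Demailly, N. Pali, *Degenerate complex Monge–Ampère equations over compact Kähler manifolds*, Internat. J. Math. 21 (2010).
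- [DGPR] E. D'Hoker, M. Green, B. Pioline, R. Russo, *Matching the $D^6\mathcal R^4$ interaction at two-loops*, arXiv:1405.6226.
- [EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *A priori $L^\infty$-estimates for degenerate complex Monge–Ampère equations*, Int. Math. Res. Not. (2008).
- [FT18] S. Filip, V. Tosatti, *Smooth and rough positive currents*, Ann. Inst. Fourier 68 (2018).
- [FT21] S. Filip, V. Tosatti, *Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics*, Amer. J. Math. 143 (2021).
- [FT23] S. Filip, V. Tosatti, *Canonical currents and heights for K3 surfaces*, Camb. J. Math. 11 (2023).
- [FT26] S. Filip, V. Tosatti, *Nonlinearizable embeddings of elliptic curves in rational surfaces*, arXiv:2605.04160.
- [FO] X. Fu, Z. Ouyang, *Rigid and nonrigid isotropic nef classes on K3 surfaces*, arXiv:2609.33632.
- [HHM] T. Hausel, E. Hunsicker, R. Mazzeo, *Hodge cohomology of gravitational instantons*, Duke Math. J. 122 (2004).
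- [Huy] D. Huybrechts, *Lectures on K3 surfaces*, Cambridge University Press, 2016.
- [KOP] E. Kiritsis, N. Obers, B. Pioline, *Heterotic/Type II triality and instantons on K3*, arXiv:hep-th/0001083.
- [KT] R. Kobayashi, A. Todorov, *Polarized period map for generalized K3 surfaces and the moduli of Einstein metrics*, Tohoku Math. J. 39 (1987).
- [KU] T. Koike, T. Uehara, *A gluing construction of K3 surfaces*, arXiv:1903.01444.
- [Kro] P. Kronheimer, *A Torelli-type theorem for gravitational instantons*, J. Differential Geom. 29 (1989).
- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
- [LSWY] Y.-H. Lin, S.-H. Shao, Y. Wang, X. Yin, *Supersymmetry constraints and string theory on K3*, arXiv:1508.07305.
- [SSV] N. Sibony, A. Soldatenkov, M. Verbitsky, *Rigid currents on compact hyperkähler manifolds*, arXiv:2303.11362.
- [To09] V. Tosatti, *Limits of Calabi–Yau metrics when the Kähler class degenerates*, J. Eur. Math. Soc. 11 (2009).
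- [To21] V. Tosatti, *Ricci-flat metrics and dynamics on K3 surfaces*, Boll. Unione Mat. Ital. 14 (2021).
- [To25] V. Tosatti, *Ricci-flat metrics on Calabi–Yau manifolds*, arXiv:2509.25607.
- [Yoc] J.-C. Yoccoz, *Théorème de Siegel, nombres de Bruno et polynômes quadratiques*, Astérisque 231 (1995).
- [Zag] D. Zagier, *From quadratic functions to modular functions*, in Number Theory in Progress, vol. 2, de Gruyter, 1999.
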